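\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\pp}{\mathsf p}
\newcommand{\uu}{\mathsf u}
\newcommand{\sT}{\mathsf T}
\newcommand{\jx}{\langle\xi\rangle}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}

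\title{On the contact with the boundary in two-phase porous flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Muskat problem above an impervious wall when the interface touches the wall. Smooth solutions of this kind are known to break down in finite time. We prove that every periodic Lipschitz interface with slope less than $1/\sqrt3$ generates a global solution which is $C^1$ for all positive times. This solution is unique if the initial contact angles are small, in particular for all $C^1$ data. Thus the classical solution has a unique continuation through its singularity, with neither corners nor cusps. Near the wall the slope is at most of order $1/|\log(\text{height})|$, and we show that this rate is optimal, even for $C^\infty$ data. We also prove that the interface leaves the wall in finite time and is smooth afterwards.
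\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When salt water invades an aquifer, it advances along the impervious bottom, underneath the fresh water (see \cite{bear,DS}). The interface between the fluids meets the boundary of the medium, and the points of contact move. In suitable units the flow obeys Darcy's law
\[
v=-\nabla p-(0,\rho),\qquad \nabla\cdot v=0,\qquad \pa_t\rho+v\cdot\nabla\rho=0,
\]
where $v$ is the velocity, $p$ the pressure and $\rho$ the density. In the Muskat problem with equal viscosities, $\rho=\rho^2$ below the graph of a function $f(x,t)$ and $\rho=\rho^1$ above it. We consider the stable regime and take $\rho^2-\rho^1=2\pi$.

In the whole plane the problem is locally well-posed \cite{CG} and steep interfaces may turn over \cite{CCFGL}. Solutions stay regular while the slope is bounded and uniformly continuous \cite{CGSV}, and they are global if the slope is less than one \cite{CCGS,Cam}. With impervious walls at a positive distance from the interface there is a local theory \cite{CGO,NP}, and there are global solutions under conditions relating the amplitude, the slope and the depth \cite{G}.

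The case where the interface reaches a wall is called the \emph{large amplitude regime} in \cite{GNO}. If the medium is the upper half-plane, then $f\ge0$ solves
\begin{equation}\label{muskat}
\pa_tf(x)=\sum_\pm\text{P.V.}\int_\RR\frac{(x-y)(\pa_xf(x)\pm\pa_xf(y))}{(x-y)^2+(f(x)\pm f(y))^2}\,dy,
\end{equation}
and the diffusion degenerates where $f=0$. Granero-Belinch\'on, Navarro and Ortega \cite{GNO} introduced a model of this degeneracy. They asked whether the curvature blows up, singled out corners and cusps as the possible singularities at the wall, and left open the existence theory at Lipschitz regularity.

For \eqref{muskat} itself, the closest results are those of Zlato\v s. He proved local well-posedness in $H^3$ with contact \cite{Z1}. He also proved \cite{Z2} that every nontrivial periodic solution which touches the wall and has slope at most $3/10$ leaves $C^{2,\gamma}$ in finite time, while its slope stays bounded. These results do not say whether a corner forms, or what happens after the singularity. It is observed in \cite{Z1} that a nonzero contact angle produces a logarithmically infinite velocity, so that in any theory for Lipschitz data the angle should vanish instantly. By contrast, the Dupuit approximation of \eqref{muskat} is the porous medium equation $\pa_tf=2\pi\pa_x(f\pa_xf)$, whose moving fronts have nonzero angle \cite{Vaz}. Contact problems for the Muskat flow in other settings are studied in \cite{BCG,Vas}.

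In this paper we give a global theory for \eqref{muskat} with contact. There is no condition on the contact set.

\subsection{Notation and functional framework}
We take $\TT=\RR/\mathbb Z$. Other periods follow from the scaling $f\mapsto\mu f(x/\mu,t/\mu)$. We fix
\[
0<L<1/\sqrt3 .
\]
The positive constants $C,c$ depend only on $L$, while $C_*,c_*$ may depend on further parameters. Primes denote spatial derivatives, $\jx=1+|\xi|$, $\cM$ is the Hardy--Littlewood maximal operator, and $\phi_\kappa\ge0$ is a standard mollifier. Integrals in $y$ are principal values over $\RR$ and double integrals are over $\TT\times\RR$, unless stated otherwise. We write
\[
h=x-y,\quad \Delta w=\frac{w(x)-w(y)}h,\quad \Delta_\pm=\frac{f(x)\pm f(y)}h,\quad Z_\pm=h(1+i\Delta_\pm),\quad D_\pm=|Z_\pm|^2,
\]
\[
k(h,\zeta,\eta)=\frac{-4h\zeta\eta}{(h^2+(\zeta+\eta)^2)(h^2+(\zeta-\eta)^2)} .
\]
When the arguments are omitted, $\zeta=f(x)$ and $\eta=f(y)$. Then $k=h/D_+-h/D_-$, which is antisymmetric in $(x,y)$. We set
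\[
\cK w(x)=\int k\,w(y)\,dy,\qquad b_\pm=\int\frac h{D_\pm}\,dy,\qquad b=b_++b_- .
\]
Equation \eqref{muskat} reads $\pa_tf=bf'+\cK f'=\pa_x\Psi[f]$, where
\begin{equation}\label{psi}
\Psi[f]=\sum_\pm\int\arctan\Delta_\pm\,dy=\int\!\!\int_{f(x)}^{f(y)}k(h,f(x),\eta)\,d\eta\,dy=-\int\big(\cR(\Delta_+)+\cR(\Delta_-)\big)dy
\end{equation}
and $\cR(s)=s-\arctan s$. The three integrands differ by odd functions of $h$, and the second one is absolutely integrable for bounded Lipschitz $f\ge0$. Notice that
\begin{equation}\label{theta}
\cR(\Delta_+)+\cR(\Delta_-)=\int_{-f(x)}^{f(x)}\Theta(h,f(y)+s)\,ds,\qquad \Theta(h,\eta)=\frac{\eta^2}{h(h^2+\eta^2)},
\end{equation}
with $|\pa_h\Theta|\le3\eta^2/h^4$ and $|\pa_\eta\Theta|\le2|\eta|/|h|^3$.

\begin{defi}
A weak solution of \eqref{muskat} is a continuous function $f\ge0$ on $\TT\times[0,T]$, with $\pa_xf$ bounded, such that $\pa_tf=\pa_x\Psi[f]$ in distributions. Its contact slope is
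\[
\angle(f)=\lim_{\delta\to0}\|\pa_xf\|_{L^\infty(\{f<\delta\})}.
\]
We define $\angle(f_0)$ in the same way for a function of $x$ alone.
\end{defi}

If $f_0\ge0$ is $C^1$, then $\angle(f_0)=0$.

\subsection{Statement of the results}
We start with global existence and regularity.

\begin{teo}\label{teo1}
Let $0\le f_0\in W^{1,\infty}(\TT)$ with $\|f_0'\|_{L^\infty}\le L$. Then \eqref{muskat} has a global weak solution with datum $f_0$, $|\pa_xf|\le L$ and $\angle(f)\le2\angle(f_0)$. For every $t>0$ we have $f(t)\in C^1(\TT)$ and
\begin{align}
|f'(x,t)|&\le\frac{C}{\log(t/f(x,t))}&&\text{if }0<f(x,t)<t,\label{main1}\\
|f'(x,t)-f'(y,t)|&\le C\Big(\frac{|x-y|}{\min\{f(x,t),t\}}\Big)^{3/4}&&\text{if }f(x,t)>0,\label{main2}\\
|f'(x,t)-f'(y,t)|&\le\frac C{\log(2+t/|x-y|)}&&\text{for all }x\ne y.\label{main3}
\end{align}
\end{teo}

So the contact angle vanishes instantly, and it is zero at all later times, including those at which two fronts collide. The next result gives uniqueness and stability.

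\begin{teo}\label{teo2}
There exists $\lambda_0=\lambda_0(L)>0$ with the following property. Let $f,\tilde f$ be weak solutions on $[0,T]$ whose slopes are at most $L$ everywhere and at most $\lambda_0$ below some height $\delta>0$. Then
\[
\|f-\tilde f\|_{L^\infty(\TT\times[0,T])}\le C_*\|f(0)-\tilde f(0)\|_{L^\infty}^{1/4},
\]
where $C_*$ depends on $L,T,\delta$ and an upper bound for $f,\tilde f$.

In particular, if $\angle(f_0)<\lambda_0/2$, the solution in Theorem \ref{teo1} is the only one with $|\pa_xf|\le L$ and $\angle(f)<\lambda_0$. If $f_0\in C^1$, it also coincides with every weak solution in $C([0,T],C^1(\TT))$ with the same datum.
\end{teo}

Hence the periodic solutions of \cite{Z2} have a unique global continuation in this class, and their singularity is neither a corner nor a cusp. The logarithm in \eqref{main1} cannot be improved.

\begin{teo}\label{teo3}
There exist data $0\le f_0\in C^\infty(\TT)$, arbitrarily small in $W^{1,\infty}$, and $T>0$, such that the solution satisfies
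\begin{equation}\label{sharp}
\limsup_{\eta\to0}\ \log(1/\eta)\,\sup\{|f'(x,t)|:\ f(x,t)\le\eta,\ t\le T\}>0 .
\end{equation}
In particular $f\notin L^\infty([0,T],C^{1,\gamma}(\TT))$ for every $\gamma>0$.
\end{teo}

We collect the qualitative properties in one statement.

\begin{prop}\label{prop1}
The solution constructed in Theorem \ref{teo1} has the following properties.
\begin{itemize}
\item If $f_0=0$ on $[x_1,x_2]$, then $f(t)=0$ on $[x_1+d,x_2-d]$, where $d=C_*t\log(2+1/t)$ and $C_*=C_*(L,\|f_0\|_{L^\infty})$.
\item It converges to its mean, uniformly and at an exponential rate.
\item If $\min f_0=0$ and $f_0\not\equiv0$, there is $0\le T_d<\infty$ such that $\min f(t)=0$ for $t\le T_d$, while $f$ is positive and $C^\infty$ for $t>T_d$. Moreover,
\[
\int_{T_d}^{T_d+1}\|f''(t)\|_{L^\infty}\,dt=\infty .
\]
\end{itemize}
\end{prop}

Two difficulties shape the proofs. First, the maximum principle for the slope is an equality for a V-shaped interface with its vertex on the wall, and a barrier depending only on the height gains nothing there. We add to the barrier a nonlocal term which detects that the two arms of the V approach each other. Second, the kernel of the linearized equation changes sign, even for small slopes, so comparison arguments are not available. We use instead an energy built on the convex function $W^2/\sqrt f$, where $W$ is a primitive of the perturbation.

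We do not treat the strip with two walls, or uniqueness for data with large contact angles. We also leave open whether the curvature is already unbounded at the first time at which the $H^3$ norm blows up.

\subsection{Plan of the paper}
In Section \ref{secpos} we construct global positive solutions. In Section \ref{secangle} we bound their slope near the wall and prove Theorem \ref{teo1}. Theorem \ref{teo2} is proved in Section \ref{secuni}, and Proposition \ref{prop1} and Theorem \ref{teo3} in Section \ref{secqual}. The appendix contains the results that we quote and some properties of $\Psi$.

\section{Solutions that do not touch the wall}\label{secpos}

\subsection{The equation for the slope}
Let $f$ be smooth and positive. Fix $x$ and set $a=f'(x)$, $\tau=1+ia$. Integrating $\pa_y\arctan\Delta_\pm$ we get
\begin{equation}\label{cauchy}
b+i(\cK f'-\pi)=\int\big(Z_+^{-1}+Z_-^{-1}\big)dy .
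\end{equation}
Differentiating $\pa_tf=bf'+\cK f'$ then gives
\begin{equation}\label{slope}
\pa_tf'=bf''+Q,\qquad Q=-\int\im\big[\tau^2(Z_+^{-2}+Z_-^{-2})\big]dy=\int(f'(y)-a)\,p\,dy,
\end{equation}
where
\[
p=\frac{P_1(\Delta_-)-P_3(\Delta_+)}{h^2},\qquad P_1(s)=\re\frac{\tau}{(1+is)^2},\qquad P_3(s)=\re\frac{\tau^2}{\bar\tau(1+is)^2}.
\]
The two integrands in \eqref{slope} differ by $\pa_y\im[\tau/Z_-+\tau^2/(\bar\tau Z_+)]$, whose integral is zero. We have
\begin{equation}\label{P1}
P_1(s)=\frac{1+a^2-(s-a)^2}{(1+s^2)^2},\qquad P_1(s)-P_3(s)=\frac{4a(a-s)(1+as)}{(1+a^2)(1+s^2)^2},
\end{equation}
\begin{equation}\label{P2}
|P_j(s)|\le\frac{|\tau|}{1+s^2},\qquad|P_j(s)-1|\le C(a^2+s^2),\qquad|P_j'(s)|\le C\min\{1,|a|+|s|\}.
\end{equation}
Since $3L^2<1$, we have $P_1(s)\ge c$ for $|a|,|s|\le L$. If $a=\tan\alpha\in(0,L]$, then
\[
P_3(\tan\theta)=|\tau|\cos^2\theta\cos(3\alpha-2\theta),\qquad \frac d{d\theta}P_3(\tan\theta)=2|\tau|\cos\theta\sin3(\alpha-\theta).
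\]
Thus $P_3$ increases for $\theta\in[\alpha-\pi/3,\alpha]\supset[-\alpha,\alpha]$, and $P_3\le0$ for $-\pi/2<\theta\le\alpha-\pi/3$.

The linearization of \eqref{muskat} is $\cL w=(bw+\cK w)'$. Its kernel is
\[
K(x,y)=\frac{d}{dx}k=\frac{P_1(\Delta_-)-P_1(\Delta_+)}{h^2}.
\]
If $|f'|\le L$, then $K\ge c/h^2-C/D_+$ and $|b_+'|\le C/f$. Integrating by parts and using $b+\cK1=2b_+$, we obtain
\begin{equation}\label{garding}
\int w\,\cL w=-\frac12\iint K\,(w(x)-w(y))^2+\int b_+'w^2\le-c\iint|\Delta w|^2+C\int\frac{w^2}f .
\end{equation}

We now normalize $x=0$, $f(0)=1$, and set
\[
\ell(y)=1+ay,\qquad \pp(y)=\frac1{y^2(1+y^2)}.
\]
We regard $p=p(y,\eta)$ as a function of $y$ and $\eta=f(y)$, and $Q=Q[f]$ as a functional. Both formulas for $Q[u]$ hold for every Lipschitz $u$ on $\RR$ with $u=\ell+O(|y|^3)$ at the origin. The first shows that $Q[u]=Q[|u|]$ and the second that $Q[\ell]=0$. For $a\le3/10$ the sign of $Q$ was found in \cite{Z2}. We need a quantitative version.

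\begin{lem}\label{lemQ}
Let $0<a\le L$, and let $u\ge0$ satisfy $|u'|\le a$ and $u=\ell+O(|y|^3)$ at the origin. If $\Sigma$ is the region between the graphs of $u$ and $|\ell|$, then
\[
Q[u]\le-c\,\cG[u],\qquad \cG[u]=\iint_\Sigma\min\{1,(\eta+\ell(y))^2\}\,\frac{\pp(y)}{|y|}\,dy\,d\eta .
\]
\end{lem}

\begin{proof}
Let $H(y,\eta)$ be the first integrand in \eqref{slope}. Since $Q[|\ell|]=0$,
\[
Q[u]=\int\!\!\int_{|\ell(y)|}^{u(y)}\pa_\eta H\,d\eta\,dy,\qquad \pa_\eta H=2\re\big[\tau^2(Z_+^{-3}-Z_-^{-3})\big],
\]
with absolute convergence. Put $\check p(y,\eta)=p(y,-\eta)=(P_1(\Delta_+)-P_3(\Delta_-))/h^2$. Along lines of slope $a$ we have $dp/dy=-\pa_\eta H$, and along lines of slope $-a$ we have $d\check p/dy=\pa_\eta H$. We slice $\Sigma$ by such lines and prove the inequality on each slice.

\textbf{Step 1: $y>0$.} Here $u-\ell$ is nonincreasing. A slice of slope $a$ is a half-line starting on the graph of $u$, and it contributes the value of $-p$ at its endpoint. There $|\Delta_-|\le a$ and $\Delta_+\le-|\Delta_-|$, so $P_3(\Delta_+)\le\max\{0,P_3(-|\Delta_-|)\}$. It follows that $h^2p\ge ca^2$: use \eqref{P1} if $\Delta_-\le a/2$, and $P_3(a/2)-P_3(0)\ge ca^2$ otherwise. By \eqref{P2} we also have $h^2p\ge(1+y^2)^{-1}-Ca^2$. A convex combination gives
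\[
p\ge c\,\pp(y)\ge c\int_y^\infty\frac{\pp(s)}s\,ds .
\]

\textbf{Step 2: $h=-y>0$.} Here $u+\ell$ is nonincreasing in $h$. We use the lines $\eta+\ell=e$, on which $\Delta_+=a+e/h$.

If $e<0$, the slice is a half-line starting on the graph of $u$, and it contributes the value of $-\check p$ at its endpoint. There $|\Delta_-|\le\Delta_+<a$ and $h>1/a$. Hence
\[
\check p\ge h^{-2}(P_1-P_3)(\Delta_+)\ge ca|e|h^{-3}\ge c|e|\int_h^\infty\frac{\pp(s)}s\,ds .
\]

If $0<e<2$, the slice is $h_0<h<h_1\le\infty$, with $h_0$ on the graph of $\ell$ and $h_1$ on that of $u$. It contributes $\check p(h_0)-\check p(h_1)$. On the graph of $u$ we have $P_3(\Delta_-)\le P_3(a)=P_1(a)$, with equality on the graph of $\ell$. So the contribution is at most $\Pi(h_1)-\Pi(h_0)$, where $\Pi(h)=h^{-2}(P_1(a)-P_1(a+e/h))$. With $s=e/h$, $D=1+(a+s)^2$ and $P=P_1(a+s)$,
\[
-h^3\Pi'=2(P_1(a)-P)+\frac{2s^2}{D^2}+\frac{4s(a+s)}DP .
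\]
If $P\ge0$, this is at least $2(P_1(a)-1/D)\ge c\min\{1,s^2\}$. If $P<0$, it is at least $2P_1(a)$, because $|P|\le s^2/D^2$ and $s(a+s)\le D$. In both cases $-\Pi'\ge c\min\{1,e^2\}\pp(h)/h$.
\end{proof}

At a maximum point of $|f'|$ we have $f''=0$. After a reflection and a scaling, Lemma \ref{lemQ} applies there, with any constant between $L$ and $1/\sqrt3$. Hence smooth positive solutions preserve the bound $|f'|\le L$. We call a datum or a solution \emph{regular} if it is $C^\infty$, positive and has slope at most $L$.

\subsection{Interior regularity}
We use the method of moduli of continuity of \cite{KNV}, which was applied to the Muskat problem without walls in \cite{Cam}. Here the scale of the modulus depends on the height.

\begin{prop}\label{prop2}
A regular datum $f_0$ generates a global regular solution $S_tf_0$, and it satisfies \eqref{main2}. For $t\ge t_0>0$, each derivative of $S_tf_0$ is bounded in terms of $L$, $t_0$, $\min f_0$ and $\max f_0$.
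\end{prop}

\begin{proof}
Let $f$ be the local solution of Lemma \ref{lemZ} and $g=f'$.

\textbf{Step 1: The touching point.} For small $\kappa$ and large $M$ we define
\[
\omega(r)=\begin{cases}\kappa r^{3/4},&r\le1,\\ \kappa+\kappa^2\log(1+\log r),&r\ge1,\end{cases}
\qquad \Lambda(x,t)=M\Big(\frac1{f(x,t)}+\frac1t\Big).
\]
The function $\omega$ is concave and unbounded, $\omega(r)\le\kappa r^{3/4}$, and
\begin{equation}\label{omega}
\omega'(r)\Big(\int_0^r\frac{\omega(s)}s\,ds+r\int_r^\infty\frac{\omega(s)}{s^2}\,ds\Big)\le C\kappa\frac{\omega(r)}r .
\end{equation}
We claim that $|g(x)-g(y)|<\omega(\Lambda(x,t)|x-y|)$ for $x\neq y$, which implies \eqref{main2}. This holds for small $t$. If it fails, then, as $\omega'(0)=\infty$, there is a first time with equality at some $x\ne y$. We rescale so that $\Lambda(x,t)=1$. Then $f(x),t\ge M$ and $r=|x-y|\le\omega^{-1}(2)$. Also $r\ne1$, since $\omega$ has a concave corner there. We assume $x>y$ and $g(x)-g(y)=\omega(r)$; the other signs are treated identically.

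Put $m=\omega(r)/r\ge c(\kappa)r^{-1/4}$. Below, $o(m)$ refers to $M\to\infty$ with $\kappa$ fixed. For all $z$ we have $|g(z)-g(x)|\le\omega(|z-x|)$ and $|g(z)-g(y)|\le2\omega(|z-y|)$. By \eqref{slope}, at $z=x$ and at $z=y$,
\[
\pa_tg=bg'+I(z)+O(1/f),\qquad I(z)=\int(g(z+s)-g(z))\frac{P_z(s)}{s^2}\,ds,
\]
where $c\le P_z\le C$, $P_z(0)=(1+g(z)^2)^{-1}$ and $|P_z(s)-P_z(0)|\le C\omega(|s|)$. Since $g'(x)=\omega'(r)(1+r\Lambda')$ and $g'(y)=\omega'(r)$, we get
\[
0\le I(x)-I(y)+\omega'(r)(b(x)-b(y))-r\omega'(r)(\pa_t\Lambda-b\Lambda')(x)+o(m).
\]
We have $\pa_t\Lambda-b\Lambda'=-M(f^{-2}\cK f'+t^{-2})$. Splitting the integral at $|h|=1$ and $|h|=f(x)$ gives $|\cK f'(x)|\le C\log f(x)$, so this term contributes $o(m)$. So does $b_+$. For $b_-$ we use oddness on $|s|<r$. For $|s|>r$, the slopes of the chords over $[x,x+s]$ and $[y,y+s]$ differ by at most $Cr\omega(|s|)/|s|$. Thus \eqref{omega} gives
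\begin{equation}\label{touch0}
0\le I(x)-I(y)+C\kappa m+o(m).
\end{equation}

\textbf{Step 2: The diffusion.} We use
\begin{equation}\label{coupling}
g(x+s)-g(y+s')\le\omega\big(\Lambda(x+s)|r+s-s'|\big).
\end{equation}
For $|s|\le f(x)/2$ we have $\Lambda(x+s)=1+\Lambda's+O(\min\{|s|,|s|^{7/4}\}/f)$, with $|\Lambda'|\le1/f$. Hence replacing $\Lambda(x+s)$ by $1$ costs $o(m)$ in the integrals below. Indeed, near $s=0$ we bound $\omega$ by its tangent at $r$ and use the principal value. For $|s|\ge r/4$ the error in the increments is at most $C\min\{1,|s|/f\}$, which contributes $Cf^{-1}\log(f/r)$.

Therefore the increments in $I(x)$ and $-I(y)$ can be bounded by $\pm\omega'(r)s$ for $|s|\le r$, and by $\omega(r+|s|)-\omega(r)$ for $|s|>r$.

If $r>1$, the last quantity is at most $\kappa^2\log(1+|s|/r)$, so these bounds contribute $C\kappa m$. Moreover, for each $z\in[x+r,x+2r]$, one of $g(z)-g(x)$ and $g(y)-g(z)$ is at most $-\omega(r)/2$. This gains $-cm$.

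If $r<1$, then $I(z)=P_z(0)I_0(z)+O(\kappa^2)$, where $I_0$ has the kernel $s^{-2}$, and $\kappa^2\le\kappa m$. The previous bounds give $I_0(x)\le Cm$ and $-I_0(y)\le Cm$. Take $s'=-s$ in \eqref{coupling} for $r/4<|s|<r/2$, and $s'=s$ elsewhere. The strict concavity of $r^{3/4}$ gives $I_0(x)-I_0(y)\le-cm+o(m)$. Finally, $|P_x(0)-P_y(0)|\le C\kappa$.

In both cases $I(x)-I(y)\le-cm+C\kappa m+o(m)$. This contradicts \eqref{touch0} if we choose $\kappa$ small and then $M$ large.

\textbf{Step 3: Higher derivatives.} Let $w=\pa_x^jf$, $j\ge3$, and $t\ge t_0$. Recall that $f\ge\min f_0$. The part of $\pa_tw-\cL w$ coming from $\Delta_+$ has smooth kernels, and its $L^2$ norm is at most $C_*\|w\|_{L^2}$. The rest is a sum of terms
\[
\int F(\Delta_-)\prod_{i=1}^n\Delta\pa_x^{j_i}f\,dh,\qquad n\ge2,\quad j_i\ge1,\quad \sum j_i=j+1,
\]
with $F$ bounded. For fixed $h$, the Gagliardo--Nirenberg inequality bounds the $L^2_x$ norm of the product by $C_*\|\Delta f'\|_{L^\infty}^{n-1}\|\Delta\pa_x^{j+2-n}f\|_{L^2}$. For $|h|>1$ this is at most $C_*h^{-2}\|w\|_{L^2}$. For $|h|<1$ and $j=3$, by \eqref{main2}, it is at most $C_*(|h|^{-1/4}\|\Delta w\|_{L^2}+|h|^{-3/4}\|w\|_{L^2})$. The same holds for $j>3$ once $f''$ is bounded. With \eqref{garding} we get
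\[
\frac d{dt}\|w\|_{L^2}^2+c\|w\|_{\dot H^{1/2}}^2\le C_*\|w\|_{L^2}^2 .
\]
So the solution is global. By interpolation with $\|f'\|_{L^2}\le1$, the dissipation dominates $\|w\|_{L^2}^{2+1/(j-1)}$. This gives the last assertion.
\end{proof}

\section{Vanishing of the contact angle and global existence}\label{secangle}

\begin{prop}\label{prop3}
Let $f$ be a regular solution, $\lambda\ge0$ and $\delta>0$. If $|f_0'|\le\lambda$ on $\{f_0<\delta\}$, then
\[
|f'|\le2\lambda+\frac C{\log((t+\delta)/f)}\qquad\text{on }\{f<t+\delta\}.
\]
\end{prop}

\begin{proof}
\textbf{Step 1: The barrier.} Fix a smooth even $\varphi\ge0$ with integral one, supported in $2\le|\xi|\le3$. For $0<\eta<t+\delta$ we define
\[
A(\eta,t)=\lambda+\frac1{\ep\log((t+\delta)/\eta)},\qquad \chi(x,\eta,t)=\frac1\eta\int f\Big(x+\frac{\xi\eta}A,t\Big)\varphi(\xi)\,d\xi,\qquad \cB=A+M\ep A^2\chi .
\]
Let $B(x,t)=\cB(x,f(x,t),t)$, with $B=\infty$ where $f\ge t+\delta$. Since $\chi\le1+3/A$ on the graph of $f$,
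\begin{equation}\label{BA}
A\le B\le(1+6M\ep)A\qquad\text{where }A\le3 .
\end{equation}
It suffices to prove that $|f'|<B$ for some large $M$ and small $\ep$ depending only on $L$. This inequality holds at $t=0$.

Fix $M$ and suppose that it fails for a sequence $\ep\to0$, where $f,\lambda,\delta$ may depend on $\ep$. Below, $o(1)$ refers to this sequence and $C$ does not depend on $M$. Consider the first time of equality. After a translation, a reflection and a scaling, we have $f(0)=1$ and $f'(0)=B(0)=a\in(0,L]$. The number $a$ may tend to zero. Put $A_0=A(1,t)$. Then $A_0\le a$, $A_0/a\to1$ and $\log(t+\delta)\ge1/(\ep a)$. We use the notation
\[
\xi=ay,\qquad g(\xi)=f(\xi/a),\qquad V(\xi)=|1+\xi| ,
\]
and we write $g\to V$ for locally uniform convergence.

\textbf{Step 2: Size of the barrier.} Let $\eta=f(y)$ with $A(\eta)\le2$. Then $A(8\eta)\le\frac32A(\eta)$, so \eqref{BA} gives $|f'|\le2A(\eta)$ on $\{f\le8\eta\}$. Hence $\chi(y,\eta)\le7$. Moreover $A(\eta)\le A_0+2\ep a^2\log_+\eta\le2a$ if $\log\eta\le1/(2\ep a)$. Consequently,
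\[
|f'|\le a+\ep a^2(2\log_+f+CM)\le3a\qquad\text{where }\log f\le1/(2\ep a).
\]
This applies whenever $1+3|\xi|\le e^{1/(2\ep a)}$. For larger $|\xi|$ we have $|g'|\le1/a\le C\ep|\xi|^{1/8}$. Thus, on $\RR$,
\begin{equation}\label{gbound}
|g'|\le1+CM\ep\jx^{1/8},\qquad g\le C\jx^{9/8}.
\end{equation}

On $\{|\xi|\le1,\ 1/4\le\eta\le4\}$, the first two derivatives of $A$ in $\eta$ are $O(\ep a^2)$, and those of $\cB$ in $(\xi,\eta)$ are $O(M\ep a^2)$. Here we let the derivatives of $\chi$ fall on $\varphi$. We define
\[
\beta(\xi)=\frac{\cB(\xi/a,1+\xi,t)-a}{\ep a^2},\qquad|\xi|\le\frac12,
\]
so that $\beta(0)=0$. Let $I=\{|y|\le1/(8a)\}$. We define $u$ by $u(0)=1$ and
\[
u'=af'/B\ \text{ on }I,\qquad u'=\max\{-a,\min\{a,f'\}\}\ \text{ off }I .
\]
Then $|u'|\le a$ and $u'=a+O(y^2)$ at the origin. Finally we set
\[
\gamma(\xi)=\frac{|f'-u'|(\xi/a)}{\ep a},\qquad\Gamma=\|\beta\|_{C^2}+\int\gamma\,\jx^{-7/4}d\xi .
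\]
We claim that
\begin{equation}\label{Gamma}
\Gamma\le CM,\qquad\text{and}\qquad\Gamma\le C+o(1)\ \text{ if }g\to V .
\end{equation}
The first bound holds because $\gamma\le CM\jx^{1/8}$. If $g\to V$, then $\chi$ tends to the constant $\int|\xi|\varphi$. This holds in $C^2$ along the segment used to define $\beta$, and pointwise on the graph of $g$ for $\xi\ne-1$. Also $A/a\to1$ at these points. Hence the terms containing $M$ tend to zero, $\|\beta\|_{C^2}\le C+o(1)$, and $\limsup\gamma\le2|\log V|$. Fatou's lemma gives \eqref{Gamma}.

\textbf{Step 3: Estimates for $Q$.} Let $\cG=\cG[|u|]$. We claim that
\begin{equation}\label{Qest}
Q[f]\le-c\,\cG+C\ep a^4\Gamma+o(\ep a^4).
\end{equation}
By Lemma \ref{lemQ}, we only need to bound
\[
Q[f]-Q[u]=\int(f'-u')\,p(y,f)\,dy+\int(u'-a)\big(p(y,f)-p(y,u)\big)dy .
\]
Off $I$, for $|\eta|\le C\jx^{9/8}$, \eqref{P2} gives $|p|\le Ca^4\jx^{-7/4}$ and $|\pa_\eta p|\le Ca^4\jx^{-23/8}$. Since $|f-u|\le\ep|\int_0^\xi\gamma|$, both integrals contribute at most $C\ep a^4\Gamma$ there.

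On $I$, for $1/2\le\eta\le2$, we have
\[
|p|\le C\pp,\qquad|\pa_\eta p|\le\frac{C\pp}{a|y|},\qquad|f'-u'|\le|B-a|\le CM\ep a^3|y| .
\]
On $2I$ we have $u+\ell\ge1$, and $|u-\ell|=|\int_0^y(a-u')|$. The definition of $\cG$ then gives
\begin{equation}\label{gain}
\int_I(a-u')\,\pp\le C\cG,\qquad\int_I|f-\ell|\,\pp\le\frac{\cG}a+CM\ep a^3 .
\end{equation}
So the second integral contributes at most $CM\ep\,\cG$ on $I$. In the first one we write
\[
f'-u'=(B-a)-(B-a)(a-u')/a .
\]
The last term contributes at most $CM\ep\,\cG$. Replacing $B-a$ by $\ep a^2\beta(ay)$ and $p(y,f)$ by $p(y,\ell)$ costs $CM\ep a^2\int_I|f-\ell|\pp$, which is $o(1)\cG+o(\ep a^4)$. We are left with
\[
\ep a^2\int_I\beta(ay)\,p(y,\ell(y))\,dy,\qquad p(y,\ell(y))=\frac{P_3(a)-P_3(-a-2/y)}{y^2}.
\]
The function $s\mapsto P_3(s-a)$ is even when $a=0$, and its odd part is $O(a|s|/(1+s^2))$. So the odd part of $p(y,\ell(y))$ is $O(a|y|\pp)$. Since $\int y^2\pp<\infty$, the last term is at most $C\ep a^4\|\beta\|_{C^2}$. This proves \eqref{Qest}.

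\textbf{Step 4: The motion of the opposite arm.} Let $\nu=\pa_tf(0)/a=b(0)+\cK f'(0)/a$ and
\[
\cT=\frac1{a^2}\int(\pa_tf-\nu f')(\xi/A_0)\,\varphi(\xi)\,d\xi,\qquad\cX=\frac1{a^2}\int|f^2-\ell^2|\,\pp\,dy .
\]
By \eqref{gain},
\begin{equation}\label{X}
\cX\le Ca^{-3}\cG+CM\ep+C\int|g^2-V^2|\jx^{-4}d\xi .
\end{equation}
We claim that
\begin{equation}\label{T}
a^{-2}|\cK f'(0)|+|\cT|\le C(1+\cX),\qquad\text{and}\qquad\cT=\frac{2\pi}{1+a^2}+o(1)\ \text{ if }g\to V,\ \cX\to0 .
\end{equation}

We first evaluate these quantities on the function $|\ell|$, with $\pa_tf$ replaced by $\pa_x\Psi$. The integral in \eqref{cauchy} equals $-i\pi/\bar\tau$. Hence $\cK f'(0)=\pi a^2/(1+a^2)$ and $\nu=2\pi a/(1+a^2)$. The identity
\[
\int\big(\arctan(s/h-a)+\arctan a\big)dh=\frac{\pi a|s|}{1+a^2}
\]
gives $\Psi[|\ell|]=\nu\ell$. Thus $\pa_x\Psi-\nu|\ell|'$ is $0$ on the right arm and $2a\nu$ on the left one, and $\cT=2\pi/(1+a^2)$.

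Now we compare $f$ with $|\ell|$. At $x=0$ the integrand in \eqref{cauchy} is $2Z/(Z^2+\eta^2)$, with $Z=h+i$. Its $\eta$-derivative has modulus at most $4\eta(1+|y|)\pp$. For $|y|\ge1$, this derivative changes by $O(\eta\pp)$ when $Z$ is replaced by the real number $h$. Consequently,
\begin{equation}\label{Kf}
\Big|\cK f'(0)-\frac{\pi a^2}{1+a^2}\Big|\le C\int|f^2-\ell^2|\,\pp\,dy .
\end{equation}
In the same way, if we subtract the drift due to the far field,
\[
\bar b=\int_{|y|>8/a}\frac{2h}{h^2+f(y)^2}\,dy=-2\int_{|y|>8/a}\Theta(-y,f(y))\,dy,
\]
then the values of $(\nu-\bar b)/a$ for $f$ and for $|\ell|$ differ by at most $C\cX$. For $|\ell|$, pairing $y$ with $-y$ gives $\bar b=O(a^2)$.

Let $\psi$ be the derivative of $(A_0/a)\varphi(A_0\xi/a)$. Integrating by parts,
\[
\cT=\frac{\nu-\bar b}a\int g\psi\,d\xi-\frac1a\int\psi(\xi)\big(\Psi(\xi/a)-\bar b\,g(\xi)\big)d\xi .
\]
We insert the last formula in \eqref{psi}, symmetrize, and use \eqref{theta}. With $\Delta_\pm=a(g(\xi)\pm g(\xi'))/(\xi-\xi')$, the last term, including its sign, becomes
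\begin{multline*}
\frac1{a^2}\iint_{[-8,8]^2}\Big(\psi(\xi)\cR(\Delta_-)+\frac{\psi(\xi)-\psi(\xi')}2\cR(\Delta_+)\Big)d\xi\,d\xi'\\
+\frac1{a^2}\int\psi(\xi)\int_{|\xi'|>8}\int_{-g(\xi)}^{g(\xi)}\Big(\Theta\Big(\frac{\xi-\xi'}a,g(\xi')+s\Big)-\Theta\Big(\frac{-\xi'}a,g(\xi')\Big)\Big)ds\,d\xi'\,d\xi .
\end{multline*}
Each of the three pieces is bounded, and differs by $o(1)$ from its value at $V$ when $g\to V$, uniformly in $a$. For the first piece, use $|\cR'(s)|\le s^2$ and dominated convergence. For the second, the derivative of $a^{-2}|z|\cR(as/z)$ in $s$ is at most $as^2/(z^2+a^2s^2)$, whose integral in $z$ is $\pi s$. For the third, by \eqref{theta} and \eqref{gbound}, the bracket is $O(a^3|\xi'|^{-7/4})$, and $\pa_\eta\Theta=O(a^3)$ for bounded $\xi'$. This proves \eqref{T}.

\textbf{Step 5: Conclusion.} At the touching point, $f''=\pa_x\cB+a\pa_\eta\cB=\ep a^3\beta'(0)$ and $\pa_t(f'-B)\ge0$. By \eqref{slope},
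\[
0\le Q+(b-\nu)f''-(\pa_t\cB-\nu\pa_x\cB).
\]
Since $|\pa_tA|\le\ep a^2e^{-1/(\ep a)}=o(\ep a^4)$, the last bracket equals $M\ep a^2A_0^2\cT+o(\ep a^4)$. Using $b-\nu=-\cK f'/a$, \eqref{Qest} and \eqref{T}, we obtain
\begin{equation}\label{final}
c\,\cG\le\ep a^4\Big(C\Gamma(1+\cX)-M\frac{A_0^2}{a^2}\cT+o(1)\Big).
\end{equation}
The first bounds in \eqref{Gamma} and \eqref{T}, together with \eqref{X}, give $\cG\le CM\ep a^4$.

In the variables $(\xi,\eta)$, $a^{-4}\cG$ dominates the integral of $\min\{1,(\eta+1+\xi)^2\}\jx^{-5}$ over the region between the graphs of $|u(\xi/a)|$ and $V$. These functions are $1$-Lipschitz, so $|u(\xi/a)|\to V$ locally uniformly. Since $f\ge0$ and $|f-u|\le CM\ep\jx^{9/8}$, it follows that $g\to V$. Then \eqref{X} gives $\cX\to0$. Now the second parts of \eqref{Gamma} and \eqref{T} turn \eqref{final} into $0\le C-\pi M+o(1)$. This is a contradiction for large $M$.
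\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
The regular solutions $S_t(f_0*\phi_\ep+\ep)$ satisfy \eqref{main2}. They satisfy \eqref{main1} by Proposition \ref{prop3} with $\lambda=0$ and $\delta=\ep$. For \eqref{main3} we may assume $|x-y|\le t/4$. We use \eqref{main2} if $\max\{f(x),f(y)\}\ge\sqrt{t|x-y|}$, and \eqref{main1} otherwise.

These solutions are uniformly bounded and Lipschitz in $x$, and their fluxes are bounded. Hence a subsequence converges locally uniformly, and in $C^1$ for each $t>0$. By Lemma \ref{lemPsi} the limit is a weak solution, and it inherits the estimates. If $|f_0'|\le\lambda$ on $\{f_0<\delta\}$, then for small $\ep$ the approximate data satisfy the same with $\delta/2$. So Proposition \ref{prop3} gives $\angle(f)\le2\angle(f_0)$.
\end{proof}

\section{Uniqueness and stability}\label{secuni}

\subsection{A weighted estimate for the linearized equation}
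The primitive $W$ of a perturbation solves, to first order,
\[
\pa_tW=\cA W:=bW'+\cK W' .
\]
Notice that $\pa_tf=\cA f$ too. We define
\[
\sigma=f^{-1/4}W,\qquad v=(v_1,v_2)=(f^{3/4}W',\sigma f'),\qquad E_0=\int\sigma^2,\qquad E_1=\int|v|^2 .
\]

\begin{prop}\label{prop4}
There exist $\lambda_1,M>0$, depending only on $L$, with the following property. Let $f$ be a regular solution with $|f'|\le\lambda_1$ on $\{f<\delta\}$, and let $W$ be smooth and periodic. Then the derivative of $E[f,W]=ME_0+E_1$ in the direction $(\cA f,\cA W)$ satisfies
\[
\dot E\le C_*E .
\]
The constant $C_*$ depends on $L$, $\delta$ and an upper bound for $f$, but not on $\min f$.
\end{prop}

\begin{proof}
Unless indicated, $f,\sigma,v$ are evaluated at $x$. We set
\[
q=\frac{|v|}{\sqrt f},\quad G^2=\int|\Delta v|^2dy,\quad\cD=\int q^2,\quad\cD_1=\int G^2,\quad N(x)=\sup_y\frac{\min\{|f(y)-f(x)|,f(x)\}}{|h|}.
\]
Notice that $|f'|\le N$, that $|\Delta_-|\le N$ for $|h|<f/N$, and that $\sigma'=(v_1-v_2/4)/f$. We shall use two inequalities. The first is
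\begin{equation}\label{hardy}
|\sigma|N\le C\sqrt f\,\cM q .
\end{equation}
To prove it, we may assume that $|f(z)-f(x)|\le f(x)/2$ between $x$ and $y$, moving $y$ closer if necessary. Then $\sigma(x)(f(y)-f(x))=\int_x^y\pa_z[\sigma(z)(f(z)-f(y))]dz$, and the integrand is at most $C|v(z)|\le C\sqrt{f(x)}\,q(z)$.

The second concerns $\tilde v=(f(x)^{3/4}\Delta W,\sigma(x)\Delta_-)$. Comparing both $\tilde v$ and $v(x)$ with the mean of $v$ between $x$ and $y$, we get
\begin{equation}\label{vtilde}
|\tilde v-v(x)|\le C|h|^{1/2}G+C|h|f^{-1/2}\cM q\qquad\text{for }|h|\le f/2 .
\end{equation}

\textbf{Estimates for $E_1$:} We claim that
\begin{equation}\label{E1}
\dot E_1\le-c\,\cD_1+C\cD .
\end{equation}
Each component of $v$ is a product $mw$, with $(m,w)=(f^{3/4},W')$ or $(\sigma,f')$, and $\pa_tw=\cL w$. Hence
\begin{equation}\label{comm}
(\pa_t-\cL)(mw)=(\pa_tm-bm')w+\int K\,(m(x)-m(y))\,w(y)\,dy .
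\end{equation}
By \eqref{garding}, it suffices to bound the right-hand side, multiplied by $\sqrt f$, by $C(\cD+\cD_1)^{1/2}$ in $L^2$.

Let $\sT$ denote any finite sum of operators $w\mapsto\int_{|h|<f(x)/2}F(\Delta_-)w(y)\,dy/h$ with $F$ smooth, possibly multiplied by $f'(x)$. We have $|f^s\sT w-\sT(f^sw)|\le C\cM(f^sw)$ for $|s|\le1$, and $|v\sT f'-\sT(vf')|\le C\sqrt f\,G$. So Lemma \ref{lemCMM} gives
\begin{equation}\label{sT}
\|f^s\sT w\|_{L^2}\le C\|f^sw\|_{L^2},\qquad\|f^{-1/2}v\,\sT f'\|_{L^2}^2\le C(\cD+\cD_1).
\end{equation}
For $|h|<f/2$, both $k$ and $hK$ are kernels of such operators, up to $O(1/f)$. For $|h|\ge f/2$ we have $f(y)\le3|h|$, $|k|\le4f(x)f(y)/|h|^3$ and $|K|\le Cf(y)/|h|^3$.

The first term in \eqref{comm} is $\frac34v_1\cK f'/f$ or $f'f^{-1/4}\cK W'-\frac14v_2\cK f'/f$. It is controlled by \eqref{sT}, because
\[
\cK f'=\sT f'+O(1),\qquad f^{1/4}\cK W'=f^{1/4}\sT W'+O(\cM q).
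\]

Next consider the integral over $|h|<f/2$. For $m=f^{3/4}$ we have $\Delta m=\frac34f(y)^{-1/4}(\Delta_-+O(|h|/f))$, which gives $\sT(v_1/f)+O(f^{-1/2}\cM q)$. For $m=\sigma$ we replace $\Delta\sigma$ by $\sigma'(y)$. Since $|\sigma'(z)-\sigma'(x)|\le C|v(z)-v(x)|/f+C|z-x||v(x)|/f^2$, this gives $\sT(\sigma'f')+O(f^{-1/2}(\cM q+G))$. Both are controlled by \eqref{sT}.

For $|h|\ge f/2$ we have $|K|(|v(y)|+f(x)^{3/4}|W'(y)|)\le C|h|^{-3/2}q(y)$, whose integral is $O(f^{-1/2}\cM q)$. The only remaining term is $\sigma(x)\int_{|h|\ge f/2}Kf'(y)\,dy$. For fixed $x$, $K$ is a function of $h$ and $\eta=f(y)$, with $|K|+|h\pa_hK|\le Ch^{-2}$. We integrate by parts, using its primitive in $\eta$ that vanishes at $f(x)$:
\[
\Big|\int_{|h|\ge f/2}Kf'(y)\,dy\Big|\le\frac{CN}f+C\int_{|h|\ge f/2}\frac{|\Delta_-|}{h^2}\,dy\le\frac{CN}f .
\]
In the last step we split at $|h|=f/N$. Now \eqref{hardy} completes the proof of \eqref{E1}.

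\textbf{Splitting of $\dot E_0$:} Let $R$ be large and $\lambda_1=R^{-2}$. From now on $C_*$ may depend on $R$, but $C$ does not. We set
\[
\varepsilon(x)=\frac1R+\frac{Rf(x)}\delta,\qquad r=\frac f\varepsilon,\qquad\chi=\chi_0\Big(\frac{|h|}{r(x)}\Big),
\]
where $\chi_0$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Thus $\chi$ is a function of $(h,\zeta)$, even in $h$, with $|\pa_\zeta\chi|\le C/\zeta$. The hypothesis gives $|f'|\le\varepsilon/R$. Hence $N\le2\varepsilon/R$, $|r'|\le1/R$, and
\begin{equation}\label{near}
f(y)/f(x)=1+O(1/R),\qquad|f'(y)|+|\Delta_-|\le\frac{Cf}{Rr},\qquad|\Delta_-|\le N\qquad\text{for }|h|\le2r .
\end{equation}
Splitting at $|h|=f/N$ and at $|h|=\delta/2$, we also get
\[
\cN(x):=f(x)\int_{|h|>r(x)/2}\frac{|\Delta_-|}{h^2}\,dy\le C\varepsilon N+C_*f .
\]
We call a term \emph{admissible} if it is bounded above by $CR^{-3/4}(\cD+\cD_1)+C_*(E_0+E_1)$. By \eqref{hardy} and the maximal theorem, the following are admissible:
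\begin{equation}\label{adm}
\int(\varepsilon+\varepsilon^{3/4})\,q\,(G+\cM q),\qquad\int\frac{\sigma^2N^2}r,\qquad\int\frac{|\sigma||v|\cN}f .
\end{equation}

Put $U=(W,f)$ and $\Phi=\Phi(U)=W^2f^{-1/2}=\sigma^2$. We write $\nabla\Phi$ for its gradient in $U$ and $\Phi'$ for its spatial derivative. Then $|\Phi'|+\Phi|f'|/f\le C|\sigma||v|/f$. Since $k$ is antisymmetric and $b-\cK1=2b_-$,
\[
\dot E_0=2\int b_-\Phi'+\iint k\,\big(\nabla\Phi(x)-\nabla\Phi(y)\big)\cdot U'(y)=I_1+I_2+I_3,
\]
where $I_2$ and $I_3$ are the parts of the double integral with kernels $\chi k$ and $\bar k=(1-\chi)k$.

\textbf{Estimates for $I_1$:} We have $b_-=-\int\cR'(\Delta_-)\,dy/h$. In the part with $\chi$ we may subtract $\cR'(f'(x))$, and $|\cR'(\Delta_-)-\cR'(f')|\le2N|\Delta_--f'|$. We use \eqref{vtilde} for $|h|\le f/2$ and \eqref{hardy} for $f/2<|h|\le2r\le2Rf$. So this part, multiplied by $\sigma$, is at most $CN\log R\,\sqrt f(G+\cM q)$. As $N\log R\le2\varepsilon$, its contribution is admissible.

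In the part with $1-\chi$ we integrate by parts in $x$. We have $|\pa_x\chi|\le C/r$ and
\[
\pa_x\frac{\cR'(\Delta_-)}h=\frac1{h^2}\Big(\frac{2\Delta_-(f'-\Delta_-)}{(1+\Delta_-^2)^2}-\cR'(\Delta_-)\Big)\le\frac{(f')^2}{2h^2}.
\]
So the contribution is at most $C\int\sigma^2N^2/r$. Thus $I_1$ is admissible.

\textbf{Estimates for $I_2$:} Let $\mathfrak B=\Phi(y)-\Phi(x)-\nabla\Phi(x)\cdot(U(y)-U(x))$. Integrating by parts in $y$,
\[
I_2=-\iint\chi k\,\pa_y\mathfrak B=\iint\big(k\,\pa_y\chi-\chi K(y,x)\big)\mathfrak B .
\]
The Hessian of $\Phi$ in the direction $(\dot W,\dot f)$ is $f^{-1/2}(2\dot W^2-2\dot Ws+\frac34s^2)$ with $s=W\dot f/f$, and this form is positive definite in $(\dot W,s)$. By Taylor's formula and \eqref{near}, $\mathfrak B\ge ch^2|\tilde v|^2/f^2$ on the support of $\chi$. There $k\,\pa_y\chi\le0$. Moreover, by \eqref{P1}, \eqref{P2} and \eqref{near},
\[
h^2K(y,x)\ge\max\Big\{c-\frac{Ch^2}{f^2},\ \frac{f^2}{f^2+h^2}-\frac{Cf^2}{R^2h^2}\Big\}.
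\]
For large $R$ this is nonnegative, and it is at least $c/2$ for $|h|<c_1f$, with $c_1=c_1(L)\le1/2$. Therefore
\[
I_2\le-c\,\cD_0,\qquad\cD_0=\int_{\{r\ge f\}}\int_{|h|<c_1f}\frac{|\tilde v|^2}{f^2}\,dy\,dx .
\]

\textbf{Estimates for $I_3$:} Let $\tilde k=\bar k/\zeta$ and $Y=f\pa_W\Phi=2f^{3/4}\sigma$. Then
\[
I_3=-\iint\bar k\,\Phi'(y)+\iint\tilde k\,Y(x)W'(y)-\frac12\iint\tilde k\,\Phi(x)f'(y)=J_1+J_2+J_3 .
\]
From the formula for $k$,
\[
|k/\zeta|+|\pa_\zeta k|\le C\eta|h|^{-3},\qquad|\nabla_{\zeta,\eta}(k/\zeta)|\le C|h|^{-3}.
\]
Fix $y$. If we replace $\zeta=f(x)$ by $f(y)$, the kernels $\bar k$ and $\tilde k$ become odd in $h$. The intermediate values of $\zeta$ are values $f(z)$ with $z$ between $x$ and $y$. For these, $\bar k\neq0$ forces $|h|\ge r(y)/2$, and $\pa_\zeta\chi\ne0$ forces $\zeta$ to be comparable to $f(y)$. Hence
\[
\Big|\int\bar k\,dx\Big|+f(y)\Big|\int\tilde k\,dx\Big|\le C\cN(y).
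\]
By \eqref{adm}, $J_1$ is admissible, and so is $J_2$ with $Y(y)$ in place of $Y(x)$. Since $|Y'|\le Cf^{1/4}q$, the rest of $J_2$ is at most
\[
C\int f^{3/4}q\,\cM q\int_{|h|>r/2}\frac{(f+|h|)^{1/4}}{h^2}\,dh\,dy\le C\int(\varepsilon+\varepsilon^{3/4})\,q\,\cM q ,
\]
where all functions are evaluated at $y$. So $J_2$ is admissible.

In $J_3$ we write $\tilde k=k_0+(1-\chi)\pa_\eta\Xi$, where
\[
k_0=\tilde k(h,\zeta,\zeta),\qquad\Xi=\int_\zeta^\eta(\eta-s)\,\pa_\eta(k/\zeta)(h,\zeta,s)\,ds .
\]
The function $\beta(x)=\int k_0\,(f(y)-f(x))\,dy$ satisfies $|\beta|\le C\cN$. As $k_0$ is odd in $h$, we have $\beta'=\int k_0f'(y)\,dy+O(|f'|\cN/f)$. After an integration by parts, the contribution of $k_0$ is admissible. For the other term,
\[
\int(1-\chi)\,\pa_\eta\Xi\,f'(y)\,dy=\int(1-\chi)\,\pa_h\Xi\,dy-\int\Xi\,\pa_h\chi\,dy .
\]
The last integral is $O(N^2/r)$, because $|\Xi|\le C\Delta_-^2/|h|$. Next, $h^4\pa_h\pa_\eta(k/\zeta)$ is bounded, and it tends to $12$ as $(\zeta+\eta)/|h|\to0$. If $|h|\ge r$ and $f(x)+|h|\le\delta/R^2$, then $f(x)+f(y)\le C|h|/R$, so $\pa_h\Xi\ge0$. On the rest of the support of $1-\chi$ we have $|h|\ge c_*$. Thus $\int(1-\chi)\pa_h\Xi\,dy\ge-C_*$, and $J_3$ is admissible. We have proved
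\begin{equation}\label{E0}
\dot E_0\le-c\,\cD_0+CR^{-3/4}(\cD+\cD_1)+C_*(E_0+E_1).
\end{equation}

\textbf{Obtaining uniform estimates:} Let $0<\theta\le c_1$. On $\{r\ge f\}$ we square \eqref{vtilde}, average over $|h|<\theta f$ and divide by $f$. On $\{r<f\}$ we have $f\ge c_*$. This gives
\[
\cD\le C\theta^{-1}\cD_0+C\theta\,\cD_1+C\theta^2\cD+C_*E_1 .
\]
Taking $\theta=\theta(L)$ small, \eqref{E1} becomes $\dot E_1\le-c(\cD+\cD_1)+C\cD_0+C_*E_1$. We add \eqref{E0} multiplied by a large $M=M(L)$, and then we choose $R=R(L)$ large.
\end{proof}

\subsection{Comparison of weak solutions}
We never linearize around a solution that touches the wall. Instead, we lift it and regard it as an approximate regular solution. The error formula \eqref{error} is modelled on the one for Lipschitz semigroups in \cite{Bre}.

\begin{proof}[Proof of Theorem \ref{teo2}]
Take $\lambda_0=\lambda_1/4$. Let $\cP$ be the set of regular data, below a fixed upper bound, whose slope is at most $\lambda_0$ below the height $\delta/2$. By Proposition \ref{prop3}, solutions starting in $\cP$ satisfy the hypothesis of Proposition \ref{prop4} for all times, with $c\delta$ in place of $\delta$.

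\textbf{Step 1: Nearby regular solutions.} Let $g\in\cP$, and let $\tilde g=g+W_0'$ be regular. Suppose that both range in a compact set of positive $C^\infty$ functions. The $O$-terms in this step may depend on that set. The difference $w=S_t\tilde g-S_tg$ solves $\pa_tw=\int_0^1\cL_\theta w\,d\theta$, where $\cL_\theta$ is the linearization at $S_tg+\theta w$. By \eqref{garding}, $\|w\|_{L^2}=O(\|W_0'\|_{L^2})$. By interpolation with the higher norms, $\|w\|_{C^3}=O(\|W_0'\|_{L^2}^{3/4})$.

The primitive $W=W_0+\int_0^t(\Psi[S_s\tilde g]-\Psi[S_sg])\,ds$ of $w$ solves $\pa_tW=\cA W+O(\|w\|_{C^3}^2)$ in $C^1$. Since $\|W\|_{L^2}^2\le C_*E$, Proposition \ref{prop4} gives
\begin{equation}\label{local}
\|S_t\tilde g-S_tg\|_{\dot H^{-1}}\le C_*E[g,W_0]^{1/2}+O(\|W_0'\|_{L^2}^{3/2}),\qquad t\le T .
\end{equation}
When we sum \eqref{local} over finer and finer partitions of a curve, the $O$-terms disappear. Thus, if the segment $g_\theta=g+\theta W_0'$ lies in $\cP$,
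\begin{equation}\label{segment}
\|S_t\tilde g-S_tg\|_{\dot H^{-1}}\le C_*\sup_\theta E[g_\theta,W_0]^{1/2}.
\end{equation}
Similarly, let $g\in C^1([0,T],C^\infty)$ take values in $\cP$ and solve $\pa_tg=\pa_x(\Psi[g]+\cE)$, with $\cE\in C([0,T],C^\infty)$. We apply \eqref{local}, over the time $t-s_{j+1}$, to the data $g(s_{j+1})$ and $S_{s_{j+1}-s_j}g(s_j)$. The sum telescopes, and we get
\begin{equation}\label{error}
\|g(t)-S_tg(0)\|_{\dot H^{-1}}\le C_*\int_0^tE[g(s),\cE(s)]^{1/2}ds .
\end{equation}

\textbf{Step 2: Lifting.} We may assume that $\|f(0)-\tilde f(0)\|_{L^\infty}\le\ep$ with $0<\ep<\min\{\delta,1\}/10$. Let
\[
g=f*\phi_\kappa+2\ep,\qquad\tilde g=\tilde f*\phi_\kappa+\tilde\ep,
\]
where $\tilde\ep\in[\ep,3\ep]$ makes the means equal. For small $\kappa$, both curves and the segment between their initial values lie in $\cP$. The error for $g$ is $\cE=\Psi[f]*\phi_\kappa-\Psi[g]$. By Lemma \ref{lemPsi} it is bounded in $H^1$, and at each time it converges in $H^1$, as $\kappa\to0$, to $\cE_0=\Psi[f]-\Psi[f+2\ep]$. The same lemma gives
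\[
|\cE_0|\le C_*\ep\log(1/\ep),\qquad\|\cE_0'\|_{L^2}\le C_*,\qquad|\cE_0'|\le C\ep/f .
\]
Using the second bound on $\{f\le\ep\}$ and the third on $\{f>\ep\}$, we get
\[
E[f+2\ep,\cE_0]\le C\int\Big((f+2\ep)^{-1/2}\cE_0^2+(f+2\ep)^{3/2}(\cE_0')^2\Big)\le C_*\ep^{3/2}\log^2(1/\ep).
\]
The same holds for $\tilde g$. On the segment between $g(0)$ and $\tilde g(0)$ the energy is at most $C_*\ep^{3/2}$. By \eqref{segment} and \eqref{error}, the function $w=f+2\ep-\tilde f-\tilde\ep$ satisfies
\[
\|w(t)\|_{\dot H^{-1}}\le C_*\ep^{3/4}\log(1/\ep).
\]
It has mean zero and $|w'|\le2$, so $\|w\|_{L^\infty}\le C\|w\|_{\dot H^{-1}}^{2/5}\le C_*\ep^{1/4}$. This proves the estimate and the uniqueness.

\textbf{Step 3: $C^1$ solutions.} Fix $L<L'<1/\sqrt3$. A weak solution in $C([0,T],C^1)$ has contact slope zero. If its slope is at most $L$ at some time, it stays below $L'$ for a while. The last assertion follows by continuation, applying the estimate with $L'$.
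\end{proof}

\section{Qualitative theory}\label{secqual}

\subsection{Motion of the contact set and large time dynamics}

\begin{proof}[Proof of Proposition \ref{prop1}]
\textbf{Step 1:} By \eqref{psi}, $\Psi=-f\uu$, where
\[
\uu(x)=-\int\!\!\int_{f(x)}^{f(y)}(k/\zeta)(h,f(x),\eta)\,d\eta\,dy .
\]
This also makes sense where $f(x)=0$, and there $\uu=2\int\Theta(h,f(y))\,dy$. The inner integral is $O(|h|^{-3})$ at infinity, and it is bounded by
\[
4|\Delta_-|\,\frac{f(x)+|\Delta_-||h|}{h^2+f(x)^2}.
\]
By \eqref{main1}, $|\Delta_-|\le C/\log(t/s)$ if $s=f(x)+|h|<t/2$. Since $1/(s\log^2s)$ is integrable at zero, $\uu$ is continuous for $t>0$, and $|\uu|\le C_*\log(2+1/t)$.

Let $F\in C^1(\RR\times[0,\infty))$ satisfy $\pa_xF=f$ and $\pa_tF=\Psi$. It is constant along any integral curve of $\uu$, and such curves exist by Carath\'eodory's theorem. So the mass between curves starting at $x_1$ and $x_2$ remains zero. This proves the first statement.

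\textbf{Step 2:} Let $\bar f$ be the mean. For regular solutions, Lemma \ref{lemZ} gives
\[
\frac d{dt}\|f-\bar f\|_{L^2}^2\le-c_*\int\big(f^2-\|f\|_{L^2}^2\big)^2dx\le-c_*\bar f^{\,2}\|f-\bar f\|_{L^2}^2,
\]
with $c_*$ depending only on an upper bound for $f$. The decay passes to the limit, and it is uniform because the slope is bounded.

\textbf{Step 3:} By Step 2, $T_d=\inf\{t:\min f(t)>0\}$ is finite. If $\min f(t_1)>0$, the approximating solutions are bounded below for $t\ge t_1$. By Proposition \ref{prop2}, $f$ is then positive and smooth for $t>t_1$.

Let $m(t)=\min f(t)$ and $\kappa=m\|f''\|_{L^\infty}$ for $t>T_d$. At a minimum point we rescale to height one and use \eqref{Kf}, which also holds for $a=0$. As $0\le f(y)-1\le\min\{\kappa y^2,|y|\}$ after rescaling, we get $\pa_tf\le C\kappa$. Thus $\frac d{dt}\log m\le C\|f''\|_{L^\infty}$. Since $m(T_d)=0$, the integral diverges.
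\end{proof}

\subsection{Optimality of the logarithm}
We use a test function argument of the kind that bounds waiting times for the porous medium equation (see \cite{Vaz}), at all scales at once.

\begin{proof}[Proof of Theorem \ref{teo3}]
\textbf{Step 1: The data.} Let $0\le\vartheta\le1$ be smooth, with $\vartheta=0$ on $(-\infty,1/2]$ and $\vartheta=1$ on $[1,\infty)$. For small $\mu,\varrho>0$ we set $f_0=0$ on $[-1/2,0]$ and
\[
f_0(x)=\frac{\mu x}{\log(1/x)}\,\vartheta(x/\varrho)\,(1-\vartheta(4x)),\qquad0<x\le1/2 .
\]
No constant below depends on $\varrho$. We have $\|f_0\|_{W^{1,\infty}}\le C\mu$ and $|f_0'|\le C/\log(1/f_0)$. For the last bound, use $|F'|^2\le2F\|F''\|_{L^\infty}$ for $F\ge0$ in the cutoff regions, after rescaling. Applying Proposition \ref{prop3} to $f_0+\ep$, at the height $\eta$ with $\delta=\sqrt\eta$, and letting $\ep\to0$, we get
\[
|f'|\le C/\log(1/f)\qquad\text{for all }t\ge0 .
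\]
Thus $\uu$ is bounded and continuous up to $t=0$. We place the origin on an integral curve starting at $0$. By Step 1 of the previous proof, there is $T>0$ such that $f=0$ on $[-1/4,0]$ for $t\le T$.

\textbf{Step 2: A Riccati inequality.} For small $r$ let $\lambda=C/\log(1/r)$, which bounds $|f'|$ on $I=[0,2r]$. We define
\[
U(r)=\int_0^r\frac{f(y)^2}{y^3}\,dy,\qquad\theta=\frac1{r^2}\int_0^rf(x)\Big(1-\frac xr\Big)^2dx,\qquad\psi(x)=\frac2r\Big(1-\frac xr\Big)_+ .
\]
The equation gives
\[
r^2\dot\theta=\int_0^r\psi(x)\int\Big(2f(x)\Theta(-y,f(y))-\cR(\Delta_+)-\cR(\Delta_-)\Big)dy\,dx .
\]
For $|y|\ge2r$ we have $f(y)\le C\lambda|y|(|y|/r)^{1/4}$. So, by \eqref{theta}, the inner integral over $y\notin[-1/4,2r]$ is $O(r\lambda^3)$. The same bound holds on $[-1/4,0]$, where the integrand is $-2\cR(f(x)/h)$, and for the term $\cR(\Delta_-)$ on $I$. The first term on $I$ contributes at least $-2f(x)U(2r)$. Finally, since $\psi$ is nonincreasing,
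\[
-\iint_{I\times I}\psi(x)\cR(\Delta_+)=\frac12\iint_{I\times I}|\psi(x)-\psi(y)||\cR(\Delta_+)|\ge\frac c{r^2}\int_0^rf^2,
\]
where we kept only the region $0<h<f(x)$, $x<r$. By the inequalities of Young and Cauchy--Schwarz,
\[
r\dot\theta\ge c\,\theta^2-C\big(U(2r)^2+\lambda^3\big).
\]
As $\theta$ cannot blow up, for $t+\sqrt r\le T$ we must have
\begin{equation}\label{ric}
\theta(t)\le C\Big(\sup_{[t,t+\sqrt r]}U(2r)+\lambda^{3/2}+\sqrt r\Big).
\end{equation}
Moreover $f\le Cr\sqrt{\lambda\theta}$ on $[0,r/2]$, because $f(0)=0$ and $|f'|\le\lambda$. Hence
\begin{equation}\label{block}
U(r/2)-U(r/4)\le C\lambda^{1/2}\theta^{3/2}.
\end{equation}

\textbf{Step 3: Induction on scales.} Fix a small $\ep\in(0,\mu^2)$, let $T_n=T-\sum_{j>n}2^{-j/2}$, and consider the statement
\[
(H_n)\qquad U(2^{-j},t)\le\ep/j\quad\text{for all }j\ge n,\ 0\le t\le T_n .
\]
We claim that $(H_n)$ implies $(H_{n-1})$ for $n>n_0$, where $n_0=n_0(\ep,T)$ is large and $T_{n_0}>0$. Let $t\le T_{n-1}$ and $r=2^{-j}$ with $j\ge n+1$. Then \eqref{ric} gives $\theta\le C\ep/j$, so the right-hand side of \eqref{block} is at most $C\ep^{3/2}j^{-2}$. Summing, $U(2^{-j})\le C\ep^{3/2}/j$ for $j\ge n+2$. The three remaining dyadic intervals add at most $Cn^{-2}$. This proves the claim for small $\ep$ and large $n_0$.

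If \eqref{sharp} fails, then $jU(2^{-j},t)\to0$ uniformly on $[0,T]$. So $(H_n)$ holds for large $n$, and therefore $(H_{n_0})$ holds. But $n_0$ does not depend on $\varrho$, and $n_0U(2^{-n_0},0)\to\mu^2/\log2>\ep$ as $\varrho\to0$. Hence \eqref{sharp} holds for small $\varrho$. The last assertion follows because $|f'|\le C_*f^{\gamma/(1+\gamma)}$ for nonnegative $f\in C^{1,\gamma}$.
\end{proof}

\appendix
\section{Auxiliary results}

The first lemma collects known facts. For positive data the reflected kernel is smooth and the local theory is that of \cite{CG}; see \cite{Z1} for this and for the maximum principle. The last two statements are proved in \cite{Z2}.

\begin{lem}\label{lemZ}
Let $0<f_0\in H^j(\TT)$, $j\ge3$. Then \eqref{muskat} has a unique local solution in $H^j$, whose lifespan and norm are controlled by $\|f_0\|_{H^j}$ and $\min f_0$. Its maximum does not increase and its minimum does not decrease. Its mean is conserved, and
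\[
\frac d{dt}\|f\|_{L^2}^2\le-\iint\frac{(f(x)^2-f(y)^2)^2}{2D_+D_-}.
\]
\end{lem}

\begin{lem}[\cite{CMM,CDM}]\label{lemCMM}
Let $F$ be smooth and $|f'|\le1$. Then the operator
\[
w\mapsto\sup_{s>0}\Big|\int_{|h|>s}F(\Delta f)\,w(y)\,\frac{dy}h\Big|
\]
is bounded on $L^2(\RR)$, with a bound depending only on $F$.
\end{lem}

For periodic functions and bounded ranges of $h$, the same bound on $L^2(\TT)$ follows by applying the lemma on long intervals.

\begin{lem}\label{lemPsi}
Let $f,\tilde f\ge0$ be periodic with slope at most $1$, let $0<\ep<1/2$, and let $C_*$ depend on an upper bound for $f,\tilde f$. Then:
\begin{enumerate}
\item If $\|f-\tilde f\|_{L^\infty}\le\ep$, then $\|\Psi[f]-\Psi[\tilde f]\|_{L^\infty}\le C_*\ep\log(1/\ep)$.
\item $\|\Psi[f]\|_{H^1}\le C_*$, and $|\pa_x(\Psi[f+\ep]-\Psi[f])|\le C\ep/f$ almost everywhere on $\{f>0\}$.
\item If $f>0$, then $\Psi[f*\phi_\kappa]\to\Psi[f]$ in $H^1$ as $\kappa\to0$.
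\end{enumerate}
\end{lem}

\begin{proof}
For (1), the first integrands in \eqref{psi} differ by at most $C\min\{1,\ep/|h|\}$. We use this for $|h|<1$ and the second formula for $|h|>1$. The same splitting shows that $\Psi$ is bounded.

By (1) and weak convergence, it suffices to prove (2) for smooth positive $f$. We have
\[
\Big|\frac h{D_+}-\mathbf 1_{\{|h|>f(x)\}}\frac h{D_-}\Big|\le\frac{Cf(x)}{h^2+f(x)^2},
\]
and $h/D_-=1/h+O(|h|^{-3})$ at infinity. So Lemma \ref{lemCMM} bounds the right-hand side of \eqref{muskat} in $L^2$. Adding $\ep$ to $f$ leaves $D_-$ unchanged and changes $h/D_+$ by at most $2\ep/(h^2+f(x)^2)$. This gives the pointwise bound.

For (3), put $f_\kappa=f*\phi_\kappa$. The part with $D_+$ converges because its kernel is not singular. The other part equals $\im[(1+if_\kappa')\,\mathcal C_\kappa1]$, where $\mathcal C_\kappa w=\int w(y)\,dy/Z_-$ is computed with $f_\kappa$. These operators are uniformly bounded on $L^2$. For smooth $w$,
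\[
\mathcal C_\kappa\big((1+if_\kappa')w\big)=\int\frac{w(y)-w(x)}{Z_-}\,(1+if_\kappa'(y))\,dy
\]
has a bounded integrand and uniformly convergent tails, so it converges in $L^2$. Choosing $w$ close to $1/(1+if')$ in $L^2$, we see that $\mathcal C_\kappa1$ is Cauchy in $L^2$. The limit of $\Psi[f_\kappa]$ is identified by (1).
\end{proof}

\end{document}
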